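# Ratios of critical values of Langlands–Shahidi $L$-functions over totally imaginary fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** HosseiniJafari proved a rationality theorem for the ratios of critical $L$-values in the constant terms of Eisenstein series on $G_2$ over a totally imaginary field. We prove algebraicity of these ratios for every reductive group and every maximal parabolic subgroup over such a field. The group need not be quasi-split and the cusp form need not be generic. We prove the Galois reciprocity law when each simple factor of the Levi subgroup is a special linear group or carries a regular weight. We also separate the individual $L$-functions. Applications include the twisted symmetric and exterior square $L$-functions of $\mathrm{GL}_n$ and the exterior cube $L$-functions of $\mathrm{GL}_6$, $\mathrm{GL}_7$ and $\mathrm{GL}_8$.

## 1. Introduction

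### 1.1. Known results

Let $F$ be a totally imaginary number field. Deligne's conjecture predicts that the ratio of two consecutive critical values of a motivic $L$-function over $F$ is an algebraic multiple of a power of $\pi$, with a precise reciprocity law [DR]. Harder and Raghuram [HR] proposed to study such ratios for all Langlands–Shahidi $L$-functions by Eisenstein cohomology. Over totally imaginary fields this has been done for:

- Hecke characters, by Harder [Ha];
- Rankin–Selberg $L$-functions of $\mathrm{GL}_n\times\mathrm{GL}_{n'}$, by Raghuram [Ra1] (see [LLS, JLLS] for period relations when $n'=n-1$ or $n$);
- the two maximal parabolic subgroups of $G_2$, by HosseiniJafari [HJ1].

For general groups, the results I know of are local. Raghuram [Ra2] treats the $p$-adic intertwining operators. Raghuram and Zou [RZ] compute the operator at a complex place up to an unspecified rational number, and announce that this will be used in forthcoming work. The relation between criticality and Kostant degrees is proved in [HJ2], and in one direction in [RZ].

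The global step in [Ra1, HJ1] is a Manin–Drinfeld principle, which isolates a piece of boundary cohomology by its Hecke eigenvalues. It rests on strong multiplicity one theorems that are not available in general. Our proof does not use such a principle.

### 1.2. Setting

Let $G$ be a semisimple simply connected group over $F$. A general reductive group is reduced to this case by pulling cusp forms back, which does not change the $L$-functions below. Let $P=MN$ be a maximal $F$-parabolic subgroup, $P'=MN'$ its opposite, and $T\subset M$ a maximal $F$-torus. Write $\mathbb A$ for the adeles of $F$, $G_\infty=G(F\otimes\mathbb R)$, and $\delta$ for the modulus character of $P(\mathbb A)$.

We regard Lie algebras of $F$-groups as Lie algebras over $\mathbb Q$. Let $\Delta$ be the set of roots of $\mathfrak t_{\mathbb C}$ in $\mathfrak g_{\mathbb C}=\mathfrak g\otimes_{\mathbb Q}\mathbb C$, and let $W\supset W_M$ be the Weyl groups. Each root $\alpha$ belongs to an embedding $\tau(\alpha):F\to\mathbb C$. The group $\mathrm{Aut}(\mathbb C)$ acts on roots and integral weights, and we write $\bar\alpha$ for the complex conjugate of $\alpha$.

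Let $\varpi$ be the sum of the fundamental weights attached to the simple roots outside $M$. It is a rational character of $M$. Put $j(\alpha)=\langle\varpi,\alpha^\vee\rangle$. On the roots of $\mathfrak n$ this takes the values $1,\dots,m$. It grades the dual nilradical into the Langlands–Shahidi representations $r_1,\dots,r_m$ of ${}^LM$. We normalize Satake parameters so that $r_j$, rather than its dual, occurs in the Gindikin–Karpelevich formula.

Let $\sigma$ be a cuspidal automorphic representation of $M(\mathbb A)$. Write $\sigma=\sigma_0\otimes|\varpi|^{s_0}$ with $\sigma_0$ unitary and $s_0\in\mathbb R$. If $\sigma_\infty$ is essentially tempered, it is the principal series induced from a character $\chi$ of $T_\infty$. Let $\Lambda$ be the differential of $\chi$, and put $p_\alpha=\langle\Lambda,\alpha^\vee\rangle$.

**Definition.** We call $\sigma$ *critical* if $\sigma_\infty$ is essentially tempered and
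$$p_\alpha\in\mathbb Z,\qquad p_\alpha p_{\bar\alpha}<0\qquad\text{for all }\alpha\in\Delta .$$

For essentially tempered $\sigma_\infty$ with integral $\Lambda$ we have
$$p_\alpha+p_{\bar\alpha}=2j(\alpha)s_0. \tag{1}$$
For the roots of $M$, the definition therefore says that $\delta^{1/2}\sigma$ is cohomological. A pair $\{\alpha,\bar\alpha\}$ with $j(\alpha)=j>0$ contributes $\Gamma_{\mathbb C}(s+\max(p_\alpha,p_{\bar\alpha}))$ to $L_\infty(s,\sigma,r_j)$. For these roots, the definition says that $0$ and $1$ are critical for every $L(s,\sigma,r_j)$. For $G_2$ this holds under the hypotheses of [HJ1], once the critical point is absorbed into $\sigma$.

Fix a set $\Sigma$ containing one embedding $F\to\mathbb C$ from each conjugate pair. Put
$$d_j=\tfrac12[F:\mathbb Q]\dim r_j,\qquad \epsilon_j(\sigma)=(-1)^{\#\{\alpha\,:\ j(\alpha)=j,\ p_\alpha>0,\ \tau(\alpha)\in\Sigma\}},$$
and $d=\sum d_j$, $\epsilon=\prod\epsilon_j$. Let $S$ be a finite set of places, containing the infinite ones, outside which $G$ and $\sigma$ are unramified. Let $S_f$ be its set of finite places. Define the meromorphic functions
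$$R_j^S(s,\sigma)=\epsilon_j(\sigma)\,(2\pi i)^{d_j}\,\frac{L^S(js,\sigma,r_j)}{L^S(js+1,\sigma,r_j)},\qquad R^S=\prod_{j=1}^mR_j^S .$$

The reciprocity law uses the following condition.

> **(H)** Each $F$-simple factor of $M^{\rm der}$ either is of the form $\mathrm{Res}_{F'/F}\mathrm{SL}_n$, or has $|p_\alpha|\ge2$ for all its roots (that is, its weight is regular).

### 1.3. Results

**Theorem A.** *Let $\sigma$ be critical, with $s_0\ge0$.*

1. *$R^S(s,\sigma)$ is holomorphic at $s=0$, and $R^S(0,\sigma)\in\overline{\mathbb Q}$.*
2. *If no $R^S_j$ with $j\ge2$ has a zero at $s=0$, then every $R_j^S$ is holomorphic at $0$, and $R_j^S(0,\sigma)\in\overline{\mathbb Q}$.*
3. *Assume* (H), *and let $\gamma\in\mathrm{Aut}(\mathbb C)$. There is a critical cuspidal representation ${}^\gamma\sigma$, with parameter in $W_M\gamma\Lambda$, whose Euler factors outside $S$ are the $\gamma$-conjugates of those of $\sigma$. It satisfies*
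$$\gamma\big(R^S(0,\sigma)\big)=R^S(0,{}^\gamma\sigma).$$
*In the situation of part 2, the same law holds for each $R_j^S$.*

The condition in part 2 is empty if $m=1$. It also holds whenever the Euler products with $j\ge2$ converge absolutely. This is the case for generic $\sigma$ with $s_0\ge3/2$, by [Sh1, Theorem 5.1].

The next theorem accounts for the places in $S_f$ and allows both signs of $s_0$. Let $J_v(s)$ be the standard intertwining operator from $P$ to $P'$ for $\sigma_v|\varpi|^s$. If $s_0\ge0$, let $k_v$ be the order of its pole at $s=0$. If $s_0<0$, let $-k_v$ be the order of the pole of $J_v(s)^{-1}$ at $s=0$. Put
$$R^*(\sigma)=\lim_{s\to0}R^S(s,\sigma)\prod_{v\in S_f}(1-q_v^{-s})^{-k_v}\ \in\ \mathbb C\cup\{\infty\}.$$

**Theorem B.** *Let $\sigma$ be critical. If $s_0\geq0$ then $R^*(\sigma)\in\overline{\mathbb Q}$, and if $s_0<0$ then $R^*(\sigma)^{-1}\in\overline{\mathbb Q}$. Under* (H), *the conjugates ${}^\gamma\sigma$ exist as in Theorem A, they have the same integers $k_v$, and $\gamma(R^*(\sigma))=R^*({}^\gamma\sigma)$.*

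**Completed $L$-functions.** Suppose that local factors are given at $v\in S_f$ and commute with $\mathrm{Aut}(\mathbb C)$. Suppose also that the operator they normalize (its inverse, if $s_0<0$) is holomorphic and nonzero at $s=0$. Then $\prod_jL_v(js)/L_v(js+1)$ has a pole of order exactly $k_v$. The archimedean ratio is $\prod 2\pi/p_\alpha$, taken over the roots with $j(\alpha)>0$ and $p_\alpha>0$. So Theorem B holds for the completed ratio
$$\epsilon(\sigma)\,i^{d}\prod_j\frac{L(js,\sigma,r_j)}{L(js+1,\sigma,r_j)}\bigg|_{s=0}.$$
For $G_2$ these are the local inputs used in [HJ1], so its rationality theorems are the case $G=G_2$. The factor $\epsilon(\sigma)i^d$ takes the place of the discriminant and the two signatures used there.

Here is an explicit application. Let $n\ge3$, and let $\Pi$ be a cuspidal representation of $\mathrm{GL}_n(\mathbb A)$ such that $\Pi|\det|^{(n-1)/2}$ is cohomological. Let $\psi$ be an algebraic Hecke character. For $r$ as below put $L^S(s)=L^S(s,\Pi,r\otimes\psi)$. Let $w$ be its weight, so that the centre is $(w+1)/2$.

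**Corollary C.** *Let $k$ and $k+1$ be critical integers for $L^S(s)$. Assume one of the following.*

- *(a) $r=\mathrm{Sym}^2$ or $r=\wedge^2$, and $k\ge w/2$.*
- *(b) $r=\wedge^3$, $n\in\{6,7,8\}$ and $k>w/2$; the points $2k,2k+1$ are critical for $L(s,\Pi,\wedge^6\otimes\psi^2)$; and, if $n=8$, the points $3k,3k+1$ are critical for $L(s,\Pi\otimes\omega_\Pi\psi^3)$.*

*Then*
$$(2\pi i)^{\frac12[F:\mathbb Q]\dim r}\ \frac{L^S(s)}{L^S(s+1)}\bigg|_{s=k}$$
*lies in the field of rationality $\mathbb Q(\Pi,\psi)$ of the Satake parameters. After multiplication by the sign $\epsilon_1$, it is Galois equivariant.*

Theorem A also applies to Asai and triple product $L$-functions, to the spin $L$-function of type $C_3$, to the half-spin $L$-functions of types $D_5,D_6,D_7$, and to the $L$-functions of degrees $27$ and $56$ of $E_6$ and $E_7$. As in [HJ1], all the $r_j$ must be critical at once. We do not treat fields with a real place, and we do not prove the reciprocity law without (H).

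### 1.4. Method

The framework is Harder's. We add three steps.

- We compute the archimedean operator exactly, in terms of a star operator defined over $\mathbb Q$ (Proposition 2.2).
- We show that the two constant terms of *every* cohomology class satisfy a linear relation after projection to $\sigma$ (Proposition 5.2).
- This projection is not known to be rational. We use a generic automorphism of $\mathbb C$ to get algebraicity regardless (§6.1).

## 2. The archimedean operator

Fix a critical $\sigma$. Let $\Delta^+=\{\alpha:p_\alpha>0\}$, with half-sum $\rho$, and let $\Phi=\{\alpha\in\Delta^+:j(\alpha)>0\}$. The roots of $\mathfrak n$ are $\Phi\sqcup\bar\Phi$, so $|\Phi|=d$. Put $q=|\Delta^+|/2$ and $b=q-d$.

Fix a Cartan involution $\theta$ of $G_\infty$ stabilizing $T_\infty$, with fixed group $K$. Put $K_M=K\cap M_\infty$ and $T_c=K\cap T_\infty$. We have $\theta\alpha=-\bar\alpha\neq\alpha$. Hence $\theta$ stabilizes $M_\infty$ and exchanges $N_\infty$ with $N'_\infty$. By criticality, $\theta$ also stabilizes $\Delta^+$.

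As $G$ is simply connected, $(\mathrm{Res}_{F/\mathbb Q}G)_{\mathbb C}$ has an irreducible representation $E$ of lowest weight $\rho-\Lambda$. Let $e$ be a lowest weight vector. By Kostant [Ko], $H^*(\mathfrak n_{\mathbb C},E)$ is a sum of irreducible $M$-modules, each occurring exactly once in $\wedge^*\mathfrak n_{\mathbb C}^*\otimes E$. Each is thus a canonical space of cocycles, which we call a *Kostant component*.

Let $\eta\in\wedge^d\mathfrak n_{\mathbb C}^*$ be a wedge of coordinate functionals of the root spaces in $\Phi$. Then $\eta\otimes e$ is the lowest weight vector of a Kostant component $V$. It is the unique component whose dual has the infinitesimal character of $\delta^{1/2}\sigma_\infty$. Likewise put $\eta'=\eta\circ(-\theta)\in\wedge^d\mathfrak n_{\mathbb C}'^*$. Then $\eta'\otimes e$ generates the Kostant component $V'$ for $\mathfrak n'$ that matches $\delta^{-1/2}\sigma_\infty$.

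Write $I_P$ for normalized induction and put $h=\log|\varpi|$. Evaluation at the identity (Shapiro's lemma) gives
$$C^*(\mathfrak g,K;I_P(\sigma_\infty)\otimes E)=C^*(\mathfrak p,K_M;\delta^{1/2}\sigma_\infty\otimes E)\ \supset\ C^{*-d}(\mathfrak m,K_M;\delta^{1/2}\sigma_\infty\otimes V). \tag{2}$$
The following lemma is a cochain form of a standard computation; compare [BW, III.3] and [VZ].

**Lemma 2.1.** *The complexes in* (2) *vanish in degrees below $q$. In degree $q$ both are spanned by the same nonzero cocycle $\omega$. It takes values in the $K$-type of $I_P(\sigma_\infty)$ with extreme weight $\chi|_{T_c}$, which has multiplicity one. Replacing $\sigma_\infty$ by $\sigma_\infty\otimes\mathbb C[h]$ produces no further cocycles in degrees $\le q$.*

*Proof.* Let $\mathfrak s=\mathfrak g_{\mathbb C}/\mathfrak k_{\mathbb C}$, and let $\mathfrak a$ be the image of $\mathfrak t_{\mathbb C}$ in it. As a $T_c$-module, $\mathfrak s$ is the sum of $\mathfrak a$ and one line of weight $\alpha|_{T_c}$ for each pair $\{\alpha,\theta\alpha\}$. Let $\zeta\in\wedge^q\mathfrak s^*$ be the wedge of the functionals dual to the lines with $\alpha\in\Delta^+$.

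By Frobenius reciprocity, the first complex is the $(-\Lambda)$-weight space of $T_c$ in $\wedge^*\mathfrak s^*\otimes E$. The element $H=\sum_{\alpha>0}\alpha^\vee$ is fixed by $\theta$. Its least eigenvalue on $\wedge^*\mathfrak s^*$ is $-\rho(H)$, attained on $\wedge^*\mathfrak a^*\wedge\zeta$. Its least eigenvalue on $E$ is $(\rho-\Lambda)(H)$, attained on $\mathbb Ce$. So the complex is $(\wedge^*\mathfrak a^*\wedge\zeta)\otimes e$. Let $\omega$ correspond to $\zeta\otimes e$.

The same argument applies to $M$ and $V$, with generator $\zeta_M\otimes(\eta\otimes e)$ in degree $b$. Under $\mathfrak s\cong\mathfrak m_{\mathbb C}/\mathfrak k_{M,\mathbb C}\oplus\mathfrak n_{\mathbb C}$ we may take $\zeta=\zeta_M\wedge\eta$. So the two generators agree.

For a Borel subgroup $T_\infty\subset B\subset P_\infty$, the first complex is also $C^*(\mathfrak b,T_c;\chi\delta_B^{1/2}\otimes E)$. There $\omega$ has $\mathfrak t$-weight $(\Lambda+\rho_B)-(\rho+\rho_B)+(\rho-\Lambda)=0$. Cartan's formula gives $\iota_X\mathrm d\omega=0$ for $X\in\mathfrak a$. Since the cochains of degree $q+1$ are $\mathfrak a^*\wedge\omega$, we get $\mathrm d\omega=0$. Also $\mathrm d(h^k\omega)=kh^{k-1}\mathrm dh\wedge\omega$, and $\mathrm dh\wedge\omega\ne0$ because $0\neq\mathrm dh\in\mathfrak a^*$. This proves the last assertion.

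Finally, a $K$-type in the image of $\omega:\wedge^q\mathfrak s\otimes E^\vee\to I_P(\sigma_\infty)$ contains the weight $\chi|_{T_c}$. On that weight $H$ takes its largest possible value, so it is the highest weight. The multiplicity is one by Frobenius reciprocity. ∎

The set $\Sigma$ makes $\mathfrak n'_{\mathbb R}$ a complex vector space, and so orients it. Fix a $\mathbb Q$-rational form $\Omega\in\wedge^{2d}\mathfrak n'^*$ that is positive for this orientation. The Killing form $\kappa$ of $\mathfrak g$ pairs $\mathfrak n'$ with $\mathfrak n$, and hence $\wedge^d\mathfrak n'^*$ with $\wedge^d\mathfrak n^*$. Define
$$\star:\wedge^d\mathfrak n^*\to\wedge^d\mathfrak n'^*,\qquad y\wedge\star x=\langle y,x\rangle\,\Omega .$$
This isomorphism is defined over $\mathbb Q$ and is independent of $\sigma$. With $\nu=\det_{\mathbb Q}(\mathrm{Ad}|_{\mathfrak n})$, it satisfies $g(\star x)=\nu(g)\star(gx)$ for $g\in M$. We also write $\star$ for $\star\otimes1_E$.

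Let $J_\infty(s):I_P(\sigma_\infty|\varpi|^s)\to I_{P'}(\sigma_\infty|\varpi|^s)$ be integration over $N'_\infty$ against $|\Omega|$. We view it in the compact picture, where the spaces of cochains do not depend on $s$. Write $\omega_M$ for $\omega$ regarded as a cochain of $M$ with coefficients in $V$.

**Proposition 2.2.** *We have $\star V=V'$. Under the analogue of* (2) *for $P'$,*
$$J_\infty(s)\,\omega=\epsilon(\sigma)\,(2\pi i)^d\,a(s,\sigma)\;\star\omega_M,$$
*where*
$$a(s,\sigma)=(-1)^{d(d-1)/2}\prod_{\alpha\in\Phi}\frac{\kappa(\alpha^\vee,\alpha^\vee)}{2\,(p_\alpha+j(\alpha)s)} .$$

*Proof.* **Step 1: comparing $\eta'$ with $\star\eta$.** Give $\mathfrak n'_{\mathbb R}$ the Euclidean form $-\kappa(X,\theta Y)$. Choose orthonormal coordinates $x_l,y_l$ $(1\le l\le d)$ such that the $z_l=x_l+iy_l$ are coordinate functionals of the root spaces in $\theta\Phi$. Scale $\eta$ so that $\eta'=z_1\wedge\dots\wedge z_d$. Write $\Omega=t\cdot\mathrm{vol}$, where $\mathrm{vol}=\bigwedge_l(x_l\wedge y_l)$.

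The coordinate attached to $\theta\alpha=-\bar\alpha$ is antiholomorphic for $\Sigma$ exactly when $\tau(\alpha)\in\Sigma$. Hence $t$ has sign $\epsilon(\sigma)$.

The only monomial in the $z_l,\bar z_l$ that pairs nontrivially with $\eta$ is $\overline{\eta'}$, so $\star\eta$ is a multiple of $\eta'$. We have
$$\langle\overline{\eta'},\eta\rangle=2^d,\qquad \overline{\eta'}\wedge\eta'=(-1)^{d(d-1)/2}(2i)^d\,\mathrm{vol}.$$
Therefore
$$\eta'=t^{-1}(-1)^{d(d-1)/2}\,i^d\,\star\eta. \tag{3}$$
In particular $\star V=V'$.

**Step 2: the scalar on the $K$-type.** In the compact picture, both induced representations are $\mathrm{Ind}_{T_c}^K\chi$. The operator $J_\infty(s)$ acts on the $K$-type of Lemma 2.1 by a scalar. We recall its classical computation (see [Du]).

The operator is a product of rank one operators between adjacent Borel subgroups, one for each pair $\{\alpha,\bar\alpha\}$ with $\alpha\in\Phi$. Apply such an operator to $k\mapsto\langle ku,u\rangle$, where $u$ is a unit vector of weight $\chi|_{T_c}$ in the $K$-type, and evaluate at $1$. The vector $u$ is extreme for the corresponding $\mathrm{SU}(2)$. So on the corresponding $\mathrm{SL}_2(\mathbb C)$ the section is the following function of the bottom row $(z,z')$:
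$$\overline{z'}^{\;p_\alpha-p_{\bar\alpha}}\,(|z|^2+|z'|^2)^{-p_\alpha-j(\alpha)s-1}.$$
The Euclidean measure on the root subgroup is $\kappa(\alpha^\vee,\alpha^\vee)\,dx\,dy$, where $z=x+iy$. Since $\int_{\mathbb C}(1+|z|^2)^{-p-1}dx\,dy=\pi/p$, the scalar is
$$|t|\prod_{\alpha\in\Phi}\frac{\pi\,\kappa(\alpha^\vee,\alpha^\vee)}{p_\alpha+j(\alpha)s}. \tag{4}$$

**Step 3.** We have $X\equiv-\theta X$ modulo $\mathfrak k_{\mathbb C}$. So under $\mathfrak s\cong\mathfrak m_{\mathbb C}/\mathfrak k_{M,\mathbb C}\oplus\mathfrak n'_{\mathbb C}$, the form $\zeta$ becomes $\zeta_M\wedge\eta'$. Thus $J_\infty(s)\omega$ corresponds to (4) times $\zeta_M\otimes\eta'\otimes e$. As $\star$ is $K_M$-equivariant, $\star\omega_M$ corresponds to $\zeta_M\otimes\star\eta\otimes e$. Now apply (3) and $|t|/t=\epsilon(\sigma)$. ∎

We put $a(\sigma)=a(0,\sigma)\in\mathbb Q^\times$.

## 3. The finite places

Until §6.3 we assume $s_0\ge0$. Write $\mathrm{Ind}$ for unnormalized smooth induction, and put $U_\sigma=(\delta^{1/2}\sigma)_f$. Then $I_P(\sigma_f)=\mathrm{Ind}_PU_\sigma$ and $I_{P'}(\sigma_f)=\mathrm{Ind}_{P'}(\delta^{-1}U_\sigma)$.

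Choose special maximal compact subgroups $K_v$ in good position relative to $M$. For $v\notin S$ take $K_v$ hyperspecial with $\sigma_v^{K_v\cap M}\ne0$, and put $K^S=\prod_{v\notin S}K_v$. This is possible because the hyperspecial subgroups of $M(F_v)$ are conjugate under $M_{\rm ad}(F_v)$, onto which $(M/Z_G)(F_v)$ surjects.

Choose Haar measures on the groups $N'(F_v)$ that give rational volumes to compact open sets, and volume $1$ to $K_v\cap N'$ for $v\notin S$. After scaling $\Omega$ by a positive rational number, their product with $|\Omega|$ is the Tamagawa measure. So $N'(F)\backslash N'(\mathbb A)$ has volume $1$.

For $v\notin S$, the Gindikin–Karpelevich formula [La, Sh1] says that $J_v(s)$ acts on $K_v$-fixed vectors, in the compact picture, by
$$\prod_j \frac{L(js,\sigma_v,r_j)}{L(js+1,\sigma_v,r_j)}.$$

For $v\in S_f$, the operator $J_v(s)$ is rational in $X=q_v^{-s}$, with a denominator independent of the vector [Wd, IV.1.1]. Testing on sections with small support in the big cell $PN'$ shows that it does not vanish at $s=0$. So $k_v\ge0$. Put
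$$J_v^*=(1-X)^{k_v}J_v\big|_{X=1}\neq0 .$$
If $\mathcal U$ is a nonzero finite multiple of $U_\sigma$, we obtain a nonzero map
$$J^*:(\mathrm{Ind}_P\,\mathcal U)^{K^S}\to(\mathrm{Ind}_{P'}\,\delta^{-1}\mathcal U)^{K^S}.$$
It is $J_v^*$ at $v\in S_f$, and the identity of the compact picture elsewhere. The next lemma is in the spirit of [Ra2].

**Lemma 3.1.** *Let $\mathcal U$ and $\mathcal U'$ be finite multiples of $U_\sigma$ and $U_{\sigma'}$. Let $\phi:\mathcal U\to\mathcal U'$ be a nonzero $\gamma$-linear $M(\mathbb A_f)$-map. Then $\sigma$ and $\sigma'$ have the same integers $k_v$, and $J^*(\phi\circ f)=\phi\circ J^*f$.*

*Proof.* Let $m(n')$ be the Levi part of $n'$ in the Iwasawa decomposition for $P$. For $k\in K_v$ and $\mathrm{Re}\,s\gg0$,
$$(J_v(s)f)(k)=\sum_lX^l\int_{|\varpi(m(n'))|=q_v^{-l}}f(n'k)\,dn'.$$
The domains of integration are compact and open [Wd, II.3]. So each coefficient is a finite $\mathbb Q$-linear combination of values of $f$, and it commutes with $\phi$. Hence the rational functions $J_vf$ and $J_v(\phi\circ f)$ correspond under $\phi$, with $\gamma$ acting on coefficients and fixing $X$. The same is then true of their Laurent expansions at $X=1$. Finally, $\phi$ gives a $\gamma$-linear isomorphism $U_\sigma\to U_{\sigma'}$, so the orders of the poles agree. ∎

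## 4. Rational structures

For $Q\in\{G,P,P',M\}$ put $K_Q=K\cap Q_\infty$. For an algebraic representation $L$ of $(\mathrm{Res}_{F/\mathbb Q}Q)_{\mathbb C}$ put
$$H^*(X_Q,L)=\varinjlim_{C}H^*\big(Q(F)\backslash Q(\mathbb A)/K_QC,\,L\big)=H^*\big(\mathfrak q,K_Q;C^\infty(Q(F)\backslash Q(\mathbb A))\otimes L\big),$$
where $C$ runs over the compact open subgroups of $Q(\mathbb A_f)$. At each level this is a finite sum of cohomology groups of arithmetic groups. So each $\gamma\in\mathrm{Aut}(\mathbb C)$ induces a $\gamma$-linear $Q(\mathbb A_f)$-isomorphism $H^*(X_Q,L)\to H^*(X_Q,{}^\gamma L)$, compatible with pull-backs and cup products.

By a theorem of Harder (see [Sc, §§1–2]), the inclusions of the Kostant components $L\subset\wedge^{\deg L}\mathfrak n^*_{\mathbb C}\otimes E$ induce an isomorphism
$$\bigoplus_LH^{*-\deg L}(X_M,L)\xrightarrow{\ \sim\ }H^*(X_P,E). \tag{5}$$
Its inverse is computed on cochains by averaging over $N(F)\backslash N(\mathbb A)$ and projecting to each $L$. Pulling back to $X_P$, taking the $V$-component and applying Frobenius reciprocity gives a $G(\mathbb A_f)$-map
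$$\mathrm{res}:H^q(X_G,E)\to\mathrm{Ind}_P\,H^b(X_M,V).$$

Since $M_\infty$ is connected, $\nu=\delta$ on $M_\infty$. So the map $\varphi\otimes x\mapsto\delta^{-1}\varphi\otimes\star x$ on coefficients defines an isomorphism of $M(\mathbb A_f)$-modules
$$D:\delta^{-1}\otimes H^b(X_M,V)\to H^b(X_M,V').$$
The analogue of res for $(P',V')$, followed by $D^{-1}$, is a map
$$\mathrm{res}':H^q(X_G,E)\to\mathrm{Ind}_{P'}\big(\delta^{-1}\otimes H^b(X_M,V)\big).$$

**Lemma 4.1.** *The automorphism $\gamma$ intertwines the maps* res *and* res′ *for $(E,V)$ with those for $({}^\gamma E,{}^\gamma V)$.*

*Proof.* We must check that (5) and $D$ commute with $\gamma$.

The inclusion of $L$ is a closed $P$-invariant polynomial differential form on the affine space $\mathrm{Res}_{F/\mathbb Q}(P/M)$, with values in $\mathrm{Hom}(L,E)$. The polynomial de Rham complex of this space is a resolution of the constants by $P(F)$-modules, and it is defined over $\mathbb Q$. So the form defines a class
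$$c_L\in H^{\deg L}(P(F),\mathrm{Hom}(L,E)),\qquad\text{with}\quad \gamma c_L=c_{\,{}^\gamma L}.$$
Pull-back along $P_\infty/K_M\to P_\infty/M_\infty$ is a morphism of resolutions. Hence (5) is pull-back from $X_M$ followed by cup product with $c_L$, and it commutes with $\gamma$.

In terms of local systems, $D$ is $\star$ followed by multiplication by the $\mathbb Q$-valued locally constant function $\delta_f^{-1}$. Both commute with $\gamma$. ∎

We use two theorems on the space $\mathcal A$ of automorphic forms on a reductive group.

**(F1)** The inclusion $\mathcal A\subset C^\infty$ induces an isomorphism on relative Lie algebra cohomology with algebraic coefficients [Fr, Theorem 18].

**(F2)** The space $\mathcal A$ is the direct sum of its submodules with given cuspidal support. Each of these is spanned by the Laurent coefficients of the corresponding cuspidal Eisenstein series, taken at a parameter in the closed positive chamber ([MW1, III.3], [FS, §1]).

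Let $\mathcal A_\sigma$ be the $\sigma$-isotypic space of cusp forms on $M$. By (F2) for $M$, the space $\mathcal A_\sigma[h]=\mathcal A_\sigma\otimes\mathbb C[h]$ is a canonical direct summand of $\mathcal A(M)$. By (F1) and Lemma 2.1, $H^b(X_M,V)$ has the direct summand
$$\mathcal H_\sigma=H^b(\mathfrak m,K_M;\delta^{1/2}\mathcal A_\sigma[h]\otimes V)=C^b(\mathfrak m,K_M;\delta^{1/2}\mathcal A_\sigma\otimes V).$$
It is a nonzero finite multiple of $U_\sigma$. Let $\mathrm{pr}_\sigma$ be the $M(\mathbb A_f)$-equivariant projection onto it. We do not claim that $\mathcal H_\sigma$ or $\mathrm{pr}_\sigma$ is defined over $\overline{\mathbb Q}$.

## 5. Eisenstein classes

For $f\in I_P(\mathcal A_\sigma)$ let $\mathcal E(f,s)$ be the Eisenstein series attached to $\sigma|\varpi|^s$. We use the following facts from Langlands' theory [MW1, II.1.7, IV.1, IV.3].

- The series is holomorphic on the line $\mathrm{Re}(s+s_0)=0$. To the right of this line its poles are simple, with square-integrable residues.
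- Its constant terms along $P$ and $P'$ are sums over $w\in N_{G(F)}(M)/M(F)$ of terms induced from $w(\sigma|\varpi|^s)$. In the half-plane $\mathrm{Re}(s+s_0)\ge0$ these terms are holomorphic wherever the series is.
- The terms with $w=1$ are $f$ and $M(s)f$ respectively, where $M(s)=\bigotimes_vJ_v(s)$.

**Lemma 5.1.** *$\mathcal E(f,s)$ is holomorphic at $s=0$.*

*Proof.* Otherwise $s_0>0$, and the residue generates a nonzero unitary $(\mathfrak g,K)$-module with infinitesimal character $\Lambda$. Unitarity gives $-\bar\Lambda\in W\Lambda$. Now $\langle-\bar\Lambda,\alpha^\vee\rangle=-p_{\bar\alpha}$ has the sign of $p_\alpha$ for every $\alpha$. So $-\bar\Lambda$ and $\Lambda$ lie in the same open chamber, and they are equal. By (1), $s_0=0$, a contradiction. ∎

By Lemma 2.1, $C^q(\mathfrak g,K;I_P(\mathcal A_\sigma)\otimes E)=\mathrm{Ind}_P\mathcal H_\sigma$, and this space consists of cocycles. So $\mathcal E(\cdot,0)$ defines a map
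$$\mathrm{Eis}:\mathrm{Ind}_P\mathcal H_\sigma\to H^q(X_G,E).$$

**Proposition 5.2.** *The number $R^*(\sigma)$ is finite, and the following hold.*

*(a) $\mathrm{res}\,\mathrm{Eis}(f)=f$. If $f$ is fixed by $K^S$, then $\mathrm{res}'\,\mathrm{Eis}(f)=a(\sigma)R^*(\sigma)\,J^*f$.*

*(b) Every class $c\in H^q(X_G,E)^{K^S}$ satisfies*
$$\mathrm{pr}_\sigma\,\mathrm{res}'(c)=a(\sigma)R^*(\sigma)\,J^*\big(\mathrm{pr}_\sigma\,\mathrm{res}(c)\big).$$

*Proof.* (a) Since $\Lambda$ is regular for $W$, the representations $w\sigma$ and $\sigma$ have different infinitesimal characters when $w\ne1$. By Wigner's lemma, the terms with $w\ne1$ contribute nothing to cohomology with coefficients in $V$ or $V'$. This gives the first formula, and it shows that $\mathrm{res}'\,\mathrm{Eis}(f)=D^{-1}M(0)f$.

For $f$ fixed by $K^S$, Proposition 2.2 and the Gindikin–Karpelevich formula give, in the compact picture,
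$$D^{-1}M(s)f=a(s,\sigma)\,R^S(s,\sigma)\bigotimes_{v\in S_f}J_v(s)\,f. \tag{6}$$
The left side is holomorphic at $s=0$, and $J^*\ne0$. Hence $R^*(\sigma)$ is finite, and the value of (6) at $0$ is $a(\sigma)R^*(\sigma)J^*f$.

(b) By (F1), represent $c$ by a cocycle with automorphic coefficients. By (F2), write this cocycle as $z_1+z_2$. Here $z_1$ has coefficients in the summand $\mathcal A_{[M,\sigma]}$ with cuspidal support $(M,\sigma)$, and $z_2$ has coefficients in the other summands. The constant terms of $z_2$ along $P$ and $P'$ have no component induced from $\mathcal A_\sigma[h]$. So $z_2$ contributes to neither side of (b).

By (F2) and Lemma 5.1, $\mathcal A_{[M,\sigma]}$ is spanned by the forms $\partial_s^k\mathcal E(f,s)|_{s=0}$. Taking the $\sigma$-component of the constant term along $P$ is a module map
$$\mathcal A_{[M,\sigma]}\to I_P(\mathcal A_\sigma[h]).$$
Since $w\sigma\not\cong\sigma$ for $w\neq1$, it sends $\partial_s^k\mathcal E(f,s)|_{s=0}$ to $h^kf$. It is therefore an isomorphism.

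By the last assertion of Lemma 2.1, the image of the cocycle $z_1$ involves no positive power of $h$. Thus $[z_1]=\mathrm{Eis}(f)$ for some $f\in\mathrm{Ind}_P\mathcal H_\sigma$. By (a), $f=\mathrm{pr}_\sigma\mathrm{res}(c)$, so $f$ is fixed by $K^S$. The second formula of (a) now gives (b). ∎

## 6. Proof of Theorem B

**Lemma 6.1.** *Let $\sigma'$ be cuspidal and essentially tempered at infinity, with parameter $\Lambda'\in W_M\gamma\Lambda$. Then $\sigma'$ is critical, it has the same $s_0$, and $a(\sigma')=a(\sigma)$. Its coefficient modules are ${}^\gamma E$ and ${}^\gamma V$.*

*Proof.* Both $W_M$ and $\gamma$ preserve $j$ and $\kappa$. So the multiset of triples $(p_\alpha,j(\alpha),\kappa(\alpha^\vee,\alpha^\vee))$ is the same for $\sigma$ and $\sigma'$. This multiset determines $a$. It determines $s_0$, as one sees by summing (1) over the roots of $\mathfrak n$. By (1) again, criticality is the condition $p_\alpha(2j(\alpha)s_0-p_\alpha)<0$ for all $\alpha$, so it too is determined by the multiset. The coefficient modules are determined by their infinitesimal characters. ∎

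**Proposition 6.2.** *Let $\sigma'$ be as in Lemma 6.1, and suppose that $\phi=\mathrm{pr}_{\sigma'}\circ\gamma:\mathcal H_\sigma\to\mathcal H_{\sigma'}$ is nonzero. Then $\gamma(R^*(\sigma))=R^*(\sigma')$.*

*Proof.* The map $\phi$ is $\gamma$-linear and $M(\mathbb A_f)$-equivariant. So it is injective on some irreducible summand $\mathcal U\subset\mathcal H_\sigma$, and $U_{\sigma'}\cong{}^\gamma U_\sigma$. In particular the same $S$ and $K^S$ serve for $\sigma'$.

Choose $f\in(\mathrm{Ind}_P\,\mathcal U)^{K^S}$ with $J^*f\ne0$, and put $c=\gamma\,\mathrm{Eis}(f)$. By Lemma 4.1 and Proposition 5.2(a),
$$\mathrm{pr}_{\sigma'}\mathrm{res}(c)=\phi\circ f,\qquad \mathrm{pr}_{\sigma'}\mathrm{res}'(c)=a(\sigma)\,\gamma(R^*(\sigma))\;\phi\circ J^*f .$$
By Proposition 5.2(b) for $\sigma'$ and Lemma 3.1, the second expression also equals $a(\sigma')R^*(\sigma')\,\phi\circ J^*f$. Since $\phi\circ J^*f\ne0$ and $a(\sigma')=a(\sigma)\neq0$, the result follows. ∎

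### 6.1. Algebraicity

Choose a model of $E$ over $\overline{\mathbb Q}$. It gives models of $V$ and of $H^b(X_M,V)$. The group $\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$ then acts on $H^b(X_M,V)$ through the coordinates in a $\overline{\mathbb Q}$-basis $(e_i)$.

Choose $0\ne x=\sum_{i=1}^nx_ie_i\in\mathcal H_\sigma$. Choose a linear form $\lambda$ on $H^b(X_M,V)$ that factors through $\mathrm{pr}_\sigma$ and has $\lambda(x)\ne0$. Let $\mathbb K\subset\mathbb C$ be the field generated over $\overline{\mathbb Q}$ by $R^*(\sigma)$, the $x_i$, and the numbers $\lambda_i=\lambda(e_i)$ for $i\le n$.

Choose $\gamma\in\mathrm{Aut}(\mathbb C/\overline{\mathbb Q})$ carrying a transcendence basis of $\mathbb K$ to elements algebraically independent over $\mathbb K$. Since $\overline{\mathbb Q}$ is algebraically closed, $\mathbb K$ and $\gamma\mathbb K$ are linearly disjoint over it.

The tensor $\sum\lambda_i\otimes x_i\in\mathbb K\otimes_{\overline{\mathbb Q}}\mathbb K$ is nonzero, because multiplication sends it to $\lambda(x)$. By linear disjointness,
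$$\lambda(\gamma x)=\sum\lambda_i\,\gamma(x_i)\ne0 .$$
So $\mathrm{pr}_\sigma(\gamma x)\ne0$, and Proposition 6.2 applies with $\sigma'=\sigma$. It gives
$$R^*(\sigma)=\gamma(R^*(\sigma))\in\mathbb K\cap\gamma\mathbb K=\overline{\mathbb Q}.$$

### 6.2. Reciprocity

Assume (H), and let $\gamma$ be arbitrary. The space $X_M$ is the product of a line and a space of finite volume. The inner cohomology of the latter is the image of its compactly supported cohomology, and it is preserved by $\gamma$. It contains the cuspidal cohomology, and its classes are represented by square-integrable automorphic forms [Bo, BG].

Hence $\gamma\mathcal H_\sigma$ lies in the sum of the contributions of twists $\sigma'$ of discrete automorphic representations of $M$ such that $\delta^{1/2}\sigma'_\infty$ has cohomology with coefficients in ${}^\gamma V$. These have infinitesimal character $W_M\gamma\Lambda$. The sum is a semisimple $M(\mathbb A_f)$-module, so we need only those $\sigma'$ with $U_{\sigma'}\cong{}^\gamma U_\sigma$.

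We claim that each such $\sigma'_\infty$ is essentially tempered. It suffices to check this on each $F$-simple factor $M_1$ of $M^{\rm der}$.

*Suppose the weight on $M_1$ is regular.* Then so is its $\gamma$-conjugate. A unitary representation with cohomology for a regular weight is tempered, by the classification in [VZ].

*Suppose $M_1=\mathrm{Res}_{F'/F}\mathrm{SL}_n$.* Fix a finite place $v$. The forms in $\sigma$ restrict to cusp forms on $M_1$, so $\sigma_v|_{M_1(F_v)}$ has a generic constituent. This property is preserved by $\gamma$. The constituents of $\sigma'_v|_{M_1(F_v)}$ are conjugate under $M(F_v)$, so all of them are generic.

The forms in $\sigma'$ restrict to square-integrable automorphic forms on $\mathrm{SL}_n(\mathbb A_{F'})$. Every discrete automorphic representation of $\mathrm{SL}_n$ occurs in the restriction of one of $\mathrm{GL}_n$ ([HS, Chapter 4]; see [GT, §5.1]). In our case the latter has a generic local component, so it is cuspidal by the description of the residual spectrum in [MW2]. It is therefore generic at infinity.

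A generic unitary representation of $\mathrm{GL}_n(\mathbb C)$ is induced from unitary characters and complementary series $\mu|\cdot|_{\mathbb C}^t\times\mu|\cdot|_{\mathbb C}^{-t}$ with $0<t<\frac12$ [Vo]. A complementary series would give a root with $p_\alpha=2t\notin\mathbb Z$. So the representation is tempered. This proves the claim.

By Wallach's theorem [Wa], a discrete automorphic representation that is tempered at infinity is cuspidal. So all these $\sigma'$ satisfy the hypotheses of Lemma 6.1, and $\gamma\mathcal H_\sigma\subset\bigoplus_{\sigma'}\mathcal H_{\sigma'}$. Let ${}^\gamma\sigma$ be one of them with $\mathrm{pr}_{\sigma'}\gamma\mathcal H_\sigma\ne0$. Proposition 6.2 gives the reciprocity law, and Lemma 3.1 gives the equality of the $k_v$.

It remains to identify the Euler factors. Let $v\notin S$, and let $\sigma_v$ occur in the principal series of an unramified character $\chi_v$. Then $\delta^{1/2}\sigma_v$ occurs in the unnormalized induction of $\chi_v\delta_B^{1/2}$, where $B\subset P$ is a Borel subgroup of $G_{F_v}$. As $G$ is simply connected, $\delta_B^{1/2}$ takes rational values. So ${}^\gamma\sigma_v$ is attached to $\gamma\circ\chi_v$, and its Euler factors are the $\gamma$-conjugates of those of $\sigma_v$.

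### 6.3. The case $s_0<0$

Now $\sigma$ is critical for $P'$, with exponent $-s_0>0$. So Lemma 5.1 applies to the Eisenstein series induced from $P'$. By the functional equation of intertwining operators, the term with $w=1$ in its constant term along $P$ is given by $M(s)^{-1}$.

The operator $J_v(s)^{-1}$ is a scalar rational function times the standard operator from $P'$ to $P$ [Wd, IV.3]. So its pole at $0$ has bounded order, and it has a nonzero leading coefficient in powers of $1-X$. Let $J^\dagger$ be the tensor product of these coefficients. Taking inverses in the proof of Lemma 3.1 shows that the lemma holds for $J^\dagger$.

Inverting (6) shows that $R^*(\sigma)^{-1}$ is finite. The proof of Proposition 5.2 then gives the same formulas with res and res′ exchanged, and with $(a(\sigma)R^*(\sigma))^{-1}J^\dagger$ in place of $a(\sigma)R^*(\sigma)J^*$. These formulas and Lemma 3.1 are the only inputs to Proposition 6.2, §6.1 and §6.2 that depend on the sign of $s_0$. Those arguments therefore apply to $R^*(\sigma)^{-1}$. This completes the proof of Theorem B. ∎

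## 7. Proofs of Theorem A and Corollary C

**The product.** Since $s_0\ge0$, all $k_v\ge0$. If they all vanish, then $R^S(0,\sigma)=R^*(\sigma)$. Otherwise $R^S(0,\sigma)=0$. Under (H) the same alternative holds for ${}^\gamma\sigma$, which has the same $k_v$. So Theorem B gives part 1 of Theorem A, and part 3 for the product.

**The individual factors.** We use the induction of Langlands and Shahidi, in the endoscopic form found in [Ar]. Fix $1\le j\le m$.

First let $G$ be quasi-split. Its absolute roots with $j\mid j(\alpha)$ are stable under their own reflections and under the Galois action. With the same maximal torus, they define a quasi-split group $G_j$ that has $M$ as a maximal Levi subgroup. In general, $(G,P,M)$ is obtained from its quasi-split form by twisting with a cocycle valued in $M/Z_G$. Since $Z_G\subset Z_{G_j}$, we can twist $G_j$ by the same cocycle, and the result again has Levi subgroup $M$.

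Pass to the simply connected cover of $G_j^{\rm der}$. Let $\sigma_j$ be a cuspidal constituent of the pull-back of the forms in $\sigma$ to its Levi subgroup. The roots of this group are among those of $G$, with the same $p_\alpha$ and with level $j(\alpha)/j$. So $\sigma_j$ is critical with exponent $js_0\geq0$. It is unramified outside $S$, and it satisfies (H) if $\sigma$ does. Its Langlands–Shahidi $L$-functions are those of $\sigma$ for $r_j,r_{2j},\dots$.

By the case already proved,
$$\prod_{k\ge1}R^S_{jk}(s,\sigma)=R^S(js,\sigma_j)$$
is holomorphic at $0$, with algebraic value. Under (H), $\gamma$ carries this value to the corresponding value for ${}^\gamma\sigma$. Indeed, the conjugate value depends only on the conjugated Euler factors and on $W_M\gamma\Lambda$.

Now use descending induction on $j$. The factors with $k\ge2$ are holomorphic at $0$ with algebraic values, equivariant under (H). These values are nonzero by the hypothesis of part 2. Dividing by these factors gives the assertions for $R_j^S$. This proves Theorem A. ∎

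**Proof of Corollary C.** For $r=\mathrm{Sym}^2,\wedge^2,\wedge^3$, take $G$ split with adjoint dual group of type $C_n,D_n,E_n$ respectively, and take $\widehat M$ of type $A_{n-1}$. The representation $r_1$ restricts to $r$ on $\mathrm{SL}_n(\mathbb C)$ (see the tables in [La, Sh1]). It is faithful, because $\widehat G$ is adjoint.

So $r\otimes\mathrm{id}$ factors through a surjection $\mathrm{GL}_n(\mathbb C)\times\mathbb C^\times\to\widehat M$ with central kernel. Dually there is a homomorphism $M\to\mathrm{GL}_n\times\mathrm{GL}_1$. Let $\sigma$ be a cuspidal constituent of the pull-back of $\Pi\otimes\psi|\cdot|^k$. Then $L^S(s,\sigma,r_1)=L^S(s+k)$ and $s_0=k-w/2$.

In case (a), $m=1$. In case (b), $r_2=\wedge^6\otimes\mathrm{id}^2$, and for $n=8$ there is also $r_3=\mathrm{std}\otimes\det\otimes\,\mathrm{id}^3$. By Clozel's purity lemma [Cl, Lemme 4.9], $\sigma_\infty$ is essentially tempered. So the hypotheses say that $\sigma$ is critical. Condition (H) holds because $M^{\rm der}=\mathrm{SL}_n$.

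In case (b) we must check the hypothesis of part 2 of Theorem A. Here $s_0\ge\frac12$. In the unitary normalization, the $L$-functions with $j\ge2$ are evaluated at $js_0\ge1$ and at $js_0+1\ge2$. They are Hecke or standard $L$-functions, except for one twisted exterior square when $n=8$ and $j=2$.

Hecke and standard $L$-functions converge absolutely for $\mathrm{Re}\,s>1$ and have no zero on $\mathrm{Re}\,s=1$ [JS]. The twisted exterior square is evaluated only at positive integers. It has no zero on $\mathrm{Re}\,s=1$ [Sh2]. It converges absolutely for $\mathrm{Re}\,s>3/2$, by the identity $2\,\mathrm{tr}\wedge^2t=(\mathrm{tr}\,t)^2-\mathrm{tr}\,t^2$, the Cauchy–Schwarz inequality and the convergence of the Rankin–Selberg Euler product. So the hypothesis holds.

Theorem A now gives algebraicity and equivariance. An automorphism fixing $\mathbb Q(\Pi,\psi)$ fixes the Euler factors. It also fixes the infinity types, by [Cl, Théorème 3.13] and strong multiplicity one. So it fixes the value. ∎
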